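\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{corollaryE}{Corollary E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\DTM}{\mathsf{DTM}}
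\newcommand{\gm}{\mathsf{gm}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vcd}{vcd}

\title{Equivariant Tate Motivic Tensor-Triangular Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schemeil and Sparks identified the Balmer spectrum of geometric Tate motives with $\F_p$-coefficients over a field with the homogeneous spectrum of its motivic cohomology. We extend their theorem from fields to quotient stacks, smooth or singular, over any field of characteristic different from $p$. When the field has finite virtual cohomological dimension and finitely many orderings, we show that the same spectrum classifies all localising tensor ideals of the big category. We also prove the comparison theorem with rational coefficients, without assuming any vanishing conjecture. In particular, the Schemeil--Sparks description of the integral Tate spectrum holds over every field.
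\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The Balmer spectrum of a category of motives records which motives can be built from which. It is hard to compute even for Tate motives, whose morphisms are simply motivic cohomology classes. Peter \cite{Pet} treated rational coefficients under a vanishing hypothesis. With finite coefficients, Gallauer \cite{Gal} treated algebraically closed fields and Balmer--Gallauer \cite{BG} real closed fields. Recently Schemeil and Sparks \cite[Theorem~A]{SS} proved that the comparison map
\[\varrho\colon\Spc(\DTM_\gm(k;\F_p))\longrightarrow\Spec^h(H^{*,*}_{\mathcal M}(k;\F_p))\]
is a homeomorphism for every field $k$ of characteristic different from $p$.

These spaces have dimension at most two, because the motivic cohomology of a field has few non-nilpotent classes. Equivariant motivic cohomology has many more, and this raises the following question:
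\begin{center}
\emph{Does motivic cohomology still classify Tate motives in the presence of a group action?}
\end{center}

In topology and representation theory the analogous question has a long history. Quillen \cite{Qui} described the spectrum of an equivariant cohomology ring in terms of elementary abelian subgroups. Benson--Carlson--Rickard \cite{BCR} and Benson--Iyengar--Krause \cite{BIK} used this spectrum to classify the thick and the localising ideals of modular representations. Cochains on the classifying space of a compact Lie group were treated in \cite{BGr,BCHV}. On the motivic side, Yagita \cite{Yag} proved the analogue of Quillen's theorem for Chow rings of classifying spaces; see also \cite{Tot}.

We give a positive answer over all fields. We also strengthen the theorem of Schemeil and Sparks in two ways that are visible without any group action: we classify localising ideals, and we allow rational coefficients.

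\subsection{Tate motives on quotient stacks}
By a \emph{quotient stack} over $k$ we mean a stack $\X=[Y/\GL_n]$, where $Y$ is a separated $k$-scheme of finite type. Examples are $[X/G]$ for a linear algebraic group $G$ and a $G$-quasi-projective scheme $X$, and in particular $BG$. We write $\DTM_\gm(\X;\F)$ for the thick subcategory generated by the Tate twists in the category of Borel-equivariant motives.

\begin{theoremA}
Let $k$ be a field, $p\neq\operatorname{char}(k)$ a prime, and $\X$ a quotient stack over $k$. Then
\[\varrho\colon\Spc(\DTM_\gm(\X;\F_p))\longrightarrow\Spec^h(H^{*,*}_{\mathcal M}(\X;\F_p))\]
is a homeomorphism.
\end{theoremA}

The case $\X=\Spec(k)$ is \cite[Theorem~A]{SS}, which our proof does not use. In the absence of real phenomena, the answer depends only on the subring $H^{2*,*}_{\mathcal M}(\X;\F_p)$. For smooth $\X$ this is the Chow ring modulo $p$.

\begin{corollaryB}
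Suppose that $p$ is odd or that $k$ has no ordering. Then
\[\Spc(\DTM_\gm(\X;\F_p))\cong\Spec^h(H^{2*,*}_{\mathcal M}(\X;\F_p))\times\mathbb S,\]
where $\mathbb S$ is the two-point Sierpi\'nski space.
\end{corollaryB}

Over real fields there is no such product decomposition at the prime $2$. Already for $B\Gm$ over $\R$ the spectrum is infinite (Example~\ref{ex:real}).

The proof follows Quillen's two reductions. A flag bundle replaces $\GL_n$ by $\mu_p^n$. Localising at a prime of the cohomology ring then replaces $Y$ by the fixed locus of a subgroup $D\cong\mu_p^r$. Two difficulties are specific to motives: the cohomology rings need not be Noetherian, and at the prime $2$ the real points of the fixed locus and of its twisted forms contribute. We show that each prime is nevertheless controlled by a single map from $BD_K$, with $K$ algebraically closed or real closed. The categories attached to these classifying stacks are reduced to dg modules over polynomial rings.

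\subsection{Localising ideals}
Let $\DTM(\X;\F)$ be the ind-completion of $\DTM_\gm(\X;\F)$. For a scheme, this is the usual big category of Tate motives. Put $\vcd_p(k)=\operatorname{cd}_p(k(\sqrt{-1}))$.

\begin{theoremC}
In the setting of Theorem~A, assume that $\vcd_p(k)<\infty$ and, if $p=2$, that $k$ has finitely many orderings. Then $\Spec^h(H^{*,*}_{\mathcal M}(\X;\F_p))$ is Noetherian and $\DTM(\X;\F_p)$ is stratified: support gives a bijection
\[\{\text{localising tensor ideals of }\DTM(\X;\F_p)\}\longleftrightarrow\{\text{subsets of }\Spec^h(H^{*,*}_{\mathcal M}(\X;\F_p))\}.\]
\end{theoremC}

This covers finite, local, global, algebraically closed and real closed fields. For $\X=BG$ over $\CC$, inverting the Bott element $\tau$ recovers the stratification of $C^*(BG(\CC);\F_p)$ recalled above. Some restriction on $k$ is necessary, even for $\X=\Spec(k)$ (Example~\ref{ex:fail}).

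\subsection{Rational and integral coefficients}
The integral results of \cite{SS} assume that $\Spc(\DTM_\gm(k;\Q))$ is a point. This is conjectured there for all $k$, and it follows from the vanishing conditions of \cite{Pet,Gal}, which are open for $\R$ and $\CC$.

\begin{theoremD}
For every quotient stack $\X$ over any field,
\[\varrho\colon\Spc(\DTM_\gm(\X;\Q))\longrightarrow\Spec^h(H^{*,*}_{\mathcal M}(\X;\Q))\]
is a homeomorphism.
\end{theoremD}

\begin{corollaryE}
For every field $k$, the space $\Spc(\DTM_\gm(k;\Q))$ is a point. Hence the description of $\Spc(\DTM_\gm(k;\Z[1/e]))$ in \cite[Corollary~C]{SS}, where $e$ is the exponential characteristic, holds unconditionally.
\end{corollaryE}

The extra input is Kimura's finite-dimensionality of the motive of a curve \cite{Kim}, applied to a bar construction. The idea descends from the Voevodsky--Voisin theorem that algebraically trivial cycles are smash-nilpotent, and from its use for iterated diagonals by Voisin \cite{Voi} and Kahn \cite[Proposition~4]{Kah}.

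We do not treat stacks that are not global quotients, and we do not determine the exact class of fields for which Theorem~C holds.

\section{Preliminaries}
Throughout, $\F$ is either $\Q$ or $\F_p$ with $p\neq\operatorname{char}(k)$.

\subsection{Algebras and comparison maps}
An \emph{algebra} is an $E_\infty$-algebra in the derived $\infty$-category of $\Z$-graded $\F$-vector spaces. We call this grading the weight. The cohomology $H(A)=\bigoplus H^{i,w}(A)$ of an algebra is bigraded by degree and weight, and all elements and ideals are understood to be homogeneous.

Let $\D(A)$ be the category of $A$-modules, $\Spc(A)$ the spectrum of its compact objects, and $\varrho_A\colon\Spc(A)\to\Spec^hH(A)$ the comparison map, which is a spectral map \cite{Bal}, \cite[\S2.2]{SS}. The twists of $A$ generate $\D(A)$, so a localising subcategory is an ideal exactly when it is stable under twists. We write $\Loc(M)$ for the localising ideal generated by $M$. For a finite set $I\subseteq H(A)$, put $\Kos(I)=\bigotimes_{x\in I}\cone(x)$.

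We use two standard facts.
\begin{itemize}
\item[(T1)] For compact $M$, the set $\supp(M)$ meets $\varrho_A^{-1}(\p)$ if and only if $M_\p\otimes\Kos(I)\neq0$ for all finite $I\subseteq\p$. Indeed, $\Spc(A_\p)$ is quasi-compact, and it is the preimage of the set of primes contained in $\p$ \cite[Theorem~5.4]{Bal}. If $H(A)$ is Noetherian, Nakayama's lemma then shows that $\varrho_A(\supp M)$ is the support of the module $H(M)$.
\item[(T2)] If base change along $A\to B$ detects $\otimes$-nilpotence on a compact module $N$, then $\supp(N)$ lies in the image of $\Spc(B)$ \cite[Corollary~7.8]{BG}. This applies when $N\in\Loc(B)$. For if $B$ kills $f\colon A\to M$, then it kills the telescope $\operatorname{colim}M^{\otimes m}$; hence so does $N$, and $f$ is nilpotent on $N$ by compactness.
\end{itemize}

\begin{lemma}\label{lem:topology}
Let $A\to B_i$ be maps of algebras such that each $H(B_i)$ is Noetherian and finite over $H(A)$, and such that the images of the $\Spc(B_i)$ cover $\Spc(A)$. Then $\varrho_A$ is surjective, and the images of the $\Spec^hH(B_i)$ cover $\Spec^hH(A)$. If $\varrho_A$ is injective, it is a homeomorphism.
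\end{lemma}
\begin{proof}
Let $M$ be compact. By (T1), $\varrho_A(\supp M)$ is the union of the images of the supports of the modules $H(B_i\otimes M)$. These images are closed by finiteness. So $\varrho_A(\supp M)$ is stable under specialisation. It is also closed in the constructible topology, and is therefore closed. For $M=A$ it contains every minimal prime by (T1), so it is the whole space. All the claims follow.
\end{proof}

\subsection{Minimality}
Suppose that the space $\Spec^hH(A)$ is Noetherian, so that each prime $\p$ is the radical of a finite set $I$. The modules with $\p$-local and $I$-power torsion cohomology form the localising ideal $\Loc(A_\p\otimes\Kos(I))$. We denote its $\otimes$-idempotent by $\Gamma_\p A$.

\begin{definition}
The algebra $A$ is \emph{minimal at $\p$} if $\Gamma_\p A\neq0$ and every non-zero object of $\Loc(\Gamma_\p A)$ generates this ideal.
\end{definition}

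In that case $\varrho_A^{-1}(\p)$ is a single point. It is non-empty by (T1). If the support of a compact $M$ meets it, then $M\otimes\Gamma_\p A\neq0$. So the compact $A_\p$-module $A_\p\otimes\Kos(I)$ lies in the thick ideal generated by $M_\p$, and $\supp(M)$ contains the whole fibre.

\begin{lemma}\label{lem:descent}
Let $A\to B$ be a map of algebras with $H(B)$ finite over $H(A)$.
\begin{enumerate}
\item If $H(B)$ is free of positive rank and $\varrho_B$ is injective, then $\varrho_A$ is injective.
\item Suppose that both homogeneous spectra are Noetherian and that $B$ is minimal at all primes over $\p$. Then $A$ is minimal at $\p$ in each of the following cases:
\begin{enumerate}
\item $H(B)$ is free of positive rank;
\item exactly one prime lies over $\p$, and $\Gamma_\p A\in\Loc(B)$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
The primes $\q$ over a given $\p$ are finite in number and pairwise incomparable. In the free case, $H(B)_\q$ is faithfully flat over $H(A)_\p$.

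(1) Suppose that $\supp(M)$ meets $\varrho_A^{-1}(\p)$, and let $\q$ lie over $\p$. By (T1) and faithful flatness, $M\otimes B_\q\otimes\Kos(I)\neq0$ for all finite $I\subseteq\p$. Hence $\supp(B\otimes M)$ contains a point whose prime lies between $\p H(B)$ and $\q$. This is the unique point over $\q$. Since $\Spc(B)\to\Spc(A)$ is surjective by (T2), $\supp(M)$ contains all of $\varrho_A^{-1}(\p)$. As supports separate points, this fibre has at most one point.

(2) We have $\Gamma_\p A\otimes B\simeq\bigoplus_\q\Gamma_\q B$. Let $0\neq M\in\Loc(\Gamma_\p A)$. Then $M\otimes\Gamma_\q B\neq0$ for every $\q$ over $\p$: in case (a) by faithful flatness, and in case (b) because $M\in\Loc(M\otimes B)$. Minimality of $B$ and restriction of scalars give $\Gamma_\q B\in\Loc(M)$. In both cases $\Gamma_\p A\in\Loc(\Gamma_\p A\otimes B)$, so $\Gamma_\p A\in\Loc(M)$.
\end{proof}

\begin{lemma}\label{lem:polynomial}
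Suppose that $H(A)$ is a commutative polynomial ring over $\F$ in finitely many variables, some of which may be inverted. Then $A$ is minimal at every prime.
\end{lemma}
\begin{proof}
The dg algebra $\F[x]$ with zero differential is the free $E_1$-algebra on one class, and $\F[x^{\pm1}]$ is free on one invertible class. So each variable gives an $E_1$-map to $A$. Since $A$ is $E_\infty$, these maps can be multiplied, and their product is an $E_1$-equivalence $R\to A$, where $R$ is $H(A)$ with zero differential. The resulting equivalence $\D(A)\simeq\D(R)$ need not be monoidal. However, it preserves twists and cohomology, and therefore minimality.

For $R$ we use Neeman's argument \cite{Nee}. The graded residue field $\kappa$ at $\p$ is the Koszul complex over $R_\p$ on a regular system of parameters, so $\Loc(\kappa)=\Loc(\Gamma_\p R)$. If $M$ is a non-zero object of this ideal, then $\kappa\otimes M$ is a non-zero dg $\kappa$-module. It is thus a sum of shifted twists of $\kappa$, and $\kappa\in\Loc(M)$.
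\end{proof}

\subsection{Motives of quotient stacks}\label{sec:motives}
For a scheme $Z$, let $\DM(Z;\F)$ be the category of modules over the motivic cohomology spectrum. We use its formalism freely \cite{CD}: localisation, continuity, cdh descent, and the Gysin and projective bundle theorems. Purely inseparable extensions do not change it, so $k$ may be taken perfect. By \cite[\S8]{Spi}, the Tate twists define a symmetric monoidal functor from graded complexes to $\DM(Z;\F)$. Its right adjoint sends the unit to an algebra $A_Z$, with $\D(A_Z)\simeq\DTM(Z;\F)$ and $H(A_Z)=H^{*,*}_{\mathcal M}(Z;\F)$.

For $\X=[Y/\GL_n]$, let $U_m$ be the scheme of $n\times m$ matrices of rank $n$, and put
\[\DM(\X;\F)=\lim_m\DM(Y\times^{\GL_n}U_m;\F),\qquad A_\X=\lim_mA_{Y\times^{\GL_n}U_m}.\]
This is the Borel construction of Totaro and Edidin--Graham \cite{EG,Tot}. By purity and the vanishing of motivic cohomology in negative weights, the weight $w$ part of the second tower is constant for $m\geq n+w$. Again $\DTM(\X;\F)\simeq\D(A_\X)$. We abbreviate $H(A_\X)$ to $H(\X)$.

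Let $T\subseteq\GL_n$ be the diagonal torus. Put $E=T[p]$ if $\F=\F_p$, and $E=T$ if $\F=\Q$. We record four facts.
\begin{itemize}
\item[(M1)] Let $\mathcal Z\subseteq\X$ be closed, with open complement $j\colon\mathcal U\to\X$. The cohomology of the fibre of $A_\X\to A_{\mathcal Z}$ is that of $j_!\unit$, so it is a module over $H(\mathcal U)$. If $f$ and $g$ are morphisms with $f|_{\mathcal Z}=0$ and $g|_{\mathcal U}=0$, then $f\otimes g=0$.
\item[(M2)] The module $H([Y/T])$ is finite free over $H(\X)$, with a basis in $H^{2*,*}$, by the projective bundle theorem. For $\F=\F_p$, the map $[Y/E]\to[Y/T]$ is a product of $\Gm$-torsors whose Chern classes vanish. So $H([Y/E])$ is finite free over $H([Y/T])$, with a basis pulled back from $BE$.
\item[(M3)] We have $H(Z\times B\Gm^r)=H(Z)[v_1,\dots,v_r]$ with $v_i\in H^{2,1}$. For $\F=\F_p$, the ring $H(Z\times B\mu_p^r)$ is free over this one on the square-free monomials in classes $u_1,\dots,u_r\in H^{1,1}$. Here $u_i^2=0$ if $p$ is odd, and
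\[u_i^2=\tau v_i+\rho u_i\]
if $p=2$, where $\tau\in H^{0,1}$ is the Bott element and $\rho=\{-1\}\in H^{1,1}$ \cite[Theorem~6.10]{Voe}. In particular $A_{Z\times BD}\simeq A_Z\otimes_{A_k}A_{BD}$ for these groups $D$.
\item[(M4)] A non-empty reduced separated $T$-scheme of finite type has a non-empty invariant open subscheme isomorphic to $W\times T/S$, where $S\subseteq T$ is a subgroup and $T$ acts trivially on $W$ \cite[Proposition~4.10]{Tho}.
\end{itemize}

For $\F=\F_p$ we denote by $\beta\in H^{0,p-1}(k)$ the class that becomes $\tau^{p-1}$ over $\overline k$. For odd $p$ we have $\rho=0$.

\section{The spectrum with finite coefficients}
In this section we prove Theorems~A and~C. We take $\F=\F_p$, except in Lemma~\ref{lem:fixed}, which is also needed rationally. Until \S\ref{sec:removing} we work under the assumption of Theorem~C.

\begin{hypothesis}\label{hyp}
We have $\vcd_p(k)<\infty$ and, if $p=2$, the field $k$ has finitely many orderings.
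\end{hypothesis}

We first treat schemes, and then the stacks $B\mu_p^r$ over closed fields. The general case is assembled from these two.

\subsection{Schemes}
The following lemma is a criterion for nilpotent descent in the sense of \cite{MNN}.

\begin{lemma}\label{lem:cells}
Let $A\to B$ be a map of algebras such that:
\begin{enumerate}
\item $H(A)$ vanishes in negative degrees, and $\Lambda=H^{0,*}(A)$ is $\F_p$ or a polynomial ring in one variable;
\item $H^{1,*}(A)$ is free over $\Lambda$;
\item $H(B)$ is concentrated in degree $0$ and has a $\Lambda$-basis containing $1$.
\end{enumerate}
Then every compact $A$-module $N$ whose cohomology vanishes in large degrees lies in $\Loc(B)$.
\end{lemma}
\begin{proof}
Say that a left module over an $E_1$-algebra $R$ has \emph{cells in degrees $\geq m$} if it is a transfinite extension of modules $R(w)[-i]$ with $i\geq m$. These lower bounds add under tensor products.

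Since $\Lambda$ is a free $E_1$-algebra, it maps to $A$. Let $\overline A$ be the cofibre. As $\Lambda$ is hereditary, $\overline A$ is the sum of its shifted cohomology modules, each of which has a free resolution of length one. By (1) and (2), $\overline A$ has cells in degrees $\geq1$.

The bar resolution of $B$ relative to $\Lambda$ is an exhaustive filtration by $A$-modules with layers
\[A\otimes_\Lambda(\overline A[1])^{\otimes_\Lambda r}\otimes_\Lambda B,\qquad r\geq0.\]
They have cells in degrees $\geq0$, and by (3) the first layer is free with $A$ as a summand. Hence the fibre $\xi\colon J\to A$ of $A\to B$ has cells in degrees $\geq1$, and $J^{\otimes m}$ has cells in degrees $\geq m$.

Choose $m$ such that the cohomology of $N\otimes N^\vee$ vanishes in degrees $\geq m$. The mapping spectrum from $J^{\otimes m}$ to $N\otimes N^\vee$ is the limit of a continuous tower with $1$-connective fibres, so it is $1$-connective. Thus $\xi^{\otimes m}\otimes N=0$, and $N$ is a retract of $\cone(\xi^{\otimes m})\otimes N\in\Loc(B)$.
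\end{proof}

We write $Z_r$ for the real spectrum of a scheme $Z$.

\begin{prop}\label{prop:schemes}
Let $Z$ be a separated $k$-scheme of finite type.
\begin{enumerate}
\item If $Z$ is connected and $\Spec(K)\to Z$ is a point with $K$ algebraically closed, then $\cone(\rho)\in\Loc(A_K)$ in $\D(A_Z)$.
\item Let $p=2$. Then $H(Z)[\rho^{-1}]\cong H^*(Z_r;\F_2)[\rho^{\pm1},\tau]$, and $H^*(Z_r;\F_2)$ is finite-dimensional. Let $\epsilon$ be the idempotent of a connected component of $Z_r$, and let $\Spec(K)\to Z$ be a point of this component with $K$ real closed. Then $\epsilon A_Z[\rho^{-1}]\in\Loc(A_K)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By the Beilinson--Lichtenbaum theorem, for $w\geq0$ the map $H^{i,w}(Z)\to H^i_\et(Z,\mu_p^{\otimes w})$ is bijective if $i\leq w$ and injective if $i=w+1$; see \cite{Voe2}, and \cite{BEM} for singular schemes. So there is no cohomology in negative degrees, and $H^{0,*}(Z)$ is a subring $\F_p[\tau^d]$ of $H(K)=\F_p[\tau]$. Moreover $H^{1,*}(Z)$ is torsion-free over this subring and vanishes in negative weights, so it is free.

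By Lemma~\ref{lem:cells}, it remains to see that $\cone(\rho)$ has no cohomology in large degrees. The motive of $Z$ is geometric \cite{CD}, so for this purpose we may take $Z$ smooth. The coniveau spectral sequence reduces the claim to the residue fields $F$ of $Z$, which satisfy $\vcd_p(F)\leq\vcd_p(k)+\dim Z$. Finally, $\rho\colon H^{i,w}(F)\to H^{i+1,w+1}(F)$ is bijective for $i>\vcd_p(F)$ \cite[\S2.3]{BEO}.

(2) We may assume that $\operatorname{char}(k)=0$, as otherwise $\rho$ is nilpotent and $Z_r$ is empty. Bachmann \cite[Theorem~35]{Bac} identifies $\mathsf{SH}(Z)[\rho^{-1}]$ with sheaves of spectra on $Z_r$, compatibly with pullback. The motivic cohomology spectrum is pulled back from $\Q$, so it becomes a constant sheaf. Its value $R$ is an $E_\infty$-$\F_2$-algebra with homotopy ring $\F_2[\tau/\rho]$.

The space $Z_r$ is a finite disjoint union of real spectra of varieties over real closed fields. It therefore has finite cohomological dimension and finite-dimensional cohomology \cite{Sch}. Consequently $\D(A_Z[\rho^{-1}])$ is the category of modules over $C^*(Z_r;\F_2)\otimes R$. Now apply Lemma~\ref{lem:cells} to the cochain algebra of the given component and its augmentation at the given point, with $\Lambda=\F_2$ and $N$ the unit. Tensoring with $R$ gives the last claim.
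\end{proof}

\subsection{Classifying stacks}
\begin{prop}\label{prop:BD}
Let $D=\mu_p^r$. Suppose that $K$ is algebraically closed, or that $p=2$ and $K$ is real closed. Then $A_{BD_K}$ is minimal at every prime.
\end{prop}
\begin{proof}
We work over $K$. Put $S=\Gm^r$, $A=A_{BS}$ and $B=A_{BD}$. The ring $H(K)$ is $\F_p[\tau]$ or $\F_2[\rho,\tau]$, so $A$ is minimal at every prime by (M3) and Lemma~\ref{lem:polynomial}. Let $\q$ be a prime of $H(B)$ and $\p$ its contraction to $H(A)$.

Suppose first that $K$ is algebraically closed. Then $u_i^2$ is $0$ or $\tau v_i$, so $\q$ is the only prime over $\p$. We have $BD\times_{BS}BD\cong BD\times S/D$, and the diagonal corresponds to the identity of the torus $S/D$. By freeness,
\[B\otimes_AB\simeq B\otimes_{A_K}A_{S/D}.\]
Since $\rho=0$, Proposition~\ref{prop:schemes}(1) for $S/D$ shows that $B\otimes_AB\in\Loc(B)$ in the category of $B\otimes_AB$-modules. Hence $B\otimes_AM\in\Loc(M)$ for every $B$-module $M$. Now let $0\neq M\in\Loc(\Gamma_\q B)$. As an $A$-module, $M$ generates $\Loc(\Gamma_\p A)$. Therefore
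\[\Gamma_\q B\simeq B\otimes_A\Gamma_\p A\in\Loc(B\otimes_AM)\subseteq\Loc(M).\]

Suppose next that $K$ is real closed. There are three cases.

If $\rho\in\q$, we use $A_{BD_{\overline K}}\simeq B\otimes\cone(\rho)$, whose cohomology is $H(B)/\rho$. The algebraically closed case and Lemma~\ref{lem:descent}(2b) give the claim.

If $\tau\notin\q$, we apply Lemma~\ref{lem:polynomial} to $B[\tau^{-1}]$. By (M3), its cohomology is $\F_2[\tau^{\pm1},\rho,u_1,\dots,u_r]$.

Finally, let $\tau\in\q$ and $\rho\notin\q$. Since $u_i(u_i+\rho)=\tau v_i$, exactly one of $u_i$ and $u_i+\rho$ lies outside $\q$; call it $w_i$. By (M3), the map
\[A[\rho^{-1}]\longrightarrow B[\rho^{-1},w_1^{-1},\dots,w_r^{-1}]\]
becomes an equivalence after tensoring with $\cone(\tau)$. It therefore induces an equivalence between the categories of $\tau$-power torsion modules. This equivalence carries $\Loc(\Gamma_\p A)$ onto $\Loc(\Gamma_\q B)$.
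\end{proof}

\subsection{The detecting tt-functors}
Fix $\X=[Y/\GL_n]$ and put $\Y=[Y/E]$. For the next lemma we also allow $\F=\Q$.

Let $\q$ be a prime of $H(\Y)$. The characters $\chi$ of $T$ with $c_1(\chi)\in\q$ form a subgroup. It contains the multiples of $p$ if $\F=\F_p$, and it is saturated if $\F=\Q$. Let $D\subseteq E$ be their common kernel, so that $c_1(\chi)\in\q$ exactly when $\chi|_D$ is trivial.

For each such $D$, fix a splitting $T=T_1\times T_2$ with $D=E\cap T_1$, and put $D'=E\cap T_2$. The projection $E=D\times D'\to D$ gives a map $\Y\to BD$. Choose coordinates $T_2\cong\Gm^s$, and let $c_1,\dots,c_s\in\q$ be their Chern classes. Finally, put
\[Z=Y^D,\qquad Z_N=Z\times^{D'}(\mathbb A^N\smallsetminus0)^s\quad(N\geq2).\]
Each $Z_N$ is a separated scheme of finite type, since it is a torsor under a torus over a Zariski locally trivial $Z$-bundle over $(\mathbb P^{N-1})^s$. There are maps over $BD$
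\[BD\times Z_N\longrightarrow BD\times[Z/D']=[Z/E]\longrightarrow\Y.\]

\begin{lemma}\label{lem:fixed}
With this notation, the following hold.
\begin{enumerate}
\item $(A_{BD\times Z_2})_\q\simeq(A_\Y)_\q\otimes\Kos(c_1^2,\dots,c_s^2)$ as $A_\Y$-modules.
\item At most one connected component of $Z_2$ has a non-zero idempotent in $H(BD\times Z_2)_\q$.
\item If $\F=\F_2$ and $\rho\notin\q$, the same is true of the connected components of $(Z_2)_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (M4) and Noetherian induction, $Y\smallsetminus Z$ has a finite stratification by $T$-schemes $W\times T/S$ with $D\not\subseteq S$. For each stratum choose a character that is trivial on $S$ but not on $D$. Its Chern class vanishes on that stratum and lies outside $\q$. Let $c$ be the product of these classes. By (M1), $c$ vanishes on $[(Y\smallsetminus Z)/T]$, and hence
\begin{equation}\label{eq:concentration}
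A_{[Y/T]}[c^{-1}]\simeq A_{[Z/T]}[c^{-1}].
\end{equation}
By (M2) the same holds with $E$ in place of $T$, so $(A_\Y)_\q\simeq(A_{[Z/E]})_\q$. Over $[Z/E]$, the stack $BD\times Z_N$ is a fibre product of complements of zero sections of vector bundles with Euler classes $c_i^N$. The Gysin triangles now give (1).

(2) A quotient of the graded-local ring $H(\Y)_\q$ has no non-trivial idempotents. For (2) and (3) it therefore suffices to show that the idempotents in question lie in the image of $H([Z/E])_\q=H(\Y)_\q$. The connected group $T$ preserves each component of $Z$. So the components of $Z_2$ correspond to those of $Z$, and their idempotents come from $H^{0,0}([Z/T])$.

(3) Here $k$ has characteristic $0$. Put $M=H([Z/D'])[\rho^{-1}]$. We show that the idempotents of $(Z_2)_r$ come from $M$.

First, $M$ is a finite module over $P=\F_2[\rho^{\pm1},\tau,c_1,\dots,c_s]$. By (M2), it is enough to prove this for $H([V/T_2])[\rho^{-1}]$, where $V$ is any separated $T_2$-scheme of finite type. We use induction on $\dim V$. Equivariant resolution of singularities and cdh descent allow us to assume that $V$ is smooth and connected. Gysin sequences then allow us to shrink $V$, so by (M4) we may take $[V/T_2]=W\times BS$. This is a torsor under a split torus over $W\times BT_2$. Using Gysin sequences once more, we are reduced to
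\[H(W\times BT_2)[\rho^{-1}]=H^*(W_r;\F_2)\otimes P,\]
which is finite by Proposition~\ref{prop:schemes}(2).

Second, the Gysin triangles give spectral sequences from the Koszul homology groups $H_j(c_1^N,\dots,c_s^N;M)$, $0\leq j\leq s$, to $H(Z_N)[\rho^{-1}]$. The inclusions $Z_N\subseteq Z_{N+1}$ induce the usual transition maps on Koszul homology. Since $M$ is a Noetherian $P$-module, these towers are pro-zero for $j>0$. So the tower of cokernels of $M\to H(Z_N)[\rho^{-1}]$ is pro-zero. In particular, a class on $Z_2$ that extends to every $Z_N$ comes from $M$.

Third, for a real closure $K$ of $k$ we have
\[Z_N(K)=\coprod_{\sigma\in H^1(K,D')}\bigl(Z^\sigma(K)\times(K^N\smallsetminus0)^s\bigr)/D'(K),\]
where $Z^\sigma$ is the twist of $Z$ by $\sigma$. For $N\geq2$ the set $K^N\smallsetminus0$ is semi-algebraically connected. Thus $(Z_2)_r\to(Z_N)_r$ is bijective on connected components, and the idempotents extend to every $Z_N$.
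\end{proof}

We return to $\F=\F_p$. For each of the finitely many subgroups $D\subseteq E$, choose an algebraically closed point in every component of $Z_2$. If $p=2$, also choose a real closed point in every component of $(Z_2)_r$. This gives a finite family of maps $BD_K\to\Y$, which we call the \emph{test maps}.

\begin{prop}\label{prop:cover}
For each test map, $H(\Y)\to H(BD_K)$ is finite and induces an injection on homogeneous spectra. For each prime $\q$ of $H(\Y)$, there are a test map and a finite set $I\subseteq\q$ such that
\[(A_\Y)_\q\otimes\Kos(I)\in\Loc(A_{BD_K}).\]
\end{prop}
\begin{proof}
The test maps lie over $BD$. So the image of $H(\Y)$ contains $\rho$, $\beta$ and all $u_i$ and $v_i$, which proves the first claim.

Let $D$ be attached to $\q$. If $\rho\in\q$, take the geometric point in the component singled out by Lemma~\ref{lem:fixed}(2). Extend scalars in Proposition~\ref{prop:schemes}(1) from $A_{Z_2}$ to $A_{BD\times Z_2}$, using (M3). Then restrict to $A_\Y$ and localise at $\q$. By Lemma~\ref{lem:fixed}(1), this gives the claim with $I=\{\rho,c_1^2,\dots,c_s^2\}$.

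If $\rho\notin\q$, use Lemma~\ref{lem:fixed}(3) and Proposition~\ref{prop:schemes}(2) in the same way, with $I=\{c_1^2,\dots,c_s^2\}$. In either case, if all the idempotents vanish, then the module is zero and any test map will do.
\end{proof}

\subsection{The topology and the localising ideals}
\begin{theorem}\label{thm:small}
Under Hypothesis~\ref{hyp}, the space $\Spec^hH(\X)$ is Noetherian, $A_\X$ is minimal at every prime, and the comparison map of $A_\X$ is a homeomorphism.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:cover} and (T2), applied over $(A_\Y)_\q$, every point of $\Spc(A_\Y)$ over $\q$ lifts along the test map attached to $\q$. By (M2) and (T2), $\Spc(A_\Y)\to\Spc(A_\X)$ is surjective. So Lemma~\ref{lem:topology} applies to both $A_\Y$ and $A_\X$, with the test maps as covering family. Both comparison maps are therefore surjective. Both homogeneous spectra are covered by finitely many images of Noetherian spaces, so they are Noetherian.

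Let $\q$ be a prime of $H(\Y)$. There is a point over $\q$, and it lifts along the test map attached to $\q$. Hence some prime of $H(BD_K)$ lies over $\q$, and it is unique by Proposition~\ref{prop:cover}. The same proposition gives $\Gamma_\q A_\Y\in\Loc(A_{BD_K})$. By Proposition~\ref{prop:BD} and Lemma~\ref{lem:descent}(2b), $A_\Y$ is minimal at $\q$.

By (M2) and Lemma~\ref{lem:descent}(2a), $A_\X$ is minimal at every prime. Its comparison map is then injective, and it is a homeomorphism by Lemma~\ref{lem:topology}.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Since the comparison map is a homeomorphism, $\Gamma_\p A_\X$ is the Balmer--Favi idempotent of the point over $\p$. A rigidly-compactly generated category with Noetherian spectrum is stratified as soon as each of these idempotents generates a minimal localising ideal \cite[Theorems~3.22 and~4.1]{BHS}. This condition holds by Theorem~\ref{thm:small}.
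\end{proof}

\subsection{Removing the assumption on the field}\label{sec:removing}
\begin{proof}[Proof of Theorem~A]
Let $k$ be arbitrary, with prime field $k_0$. The scheme $Y$ and its action descend to a finitely generated $k_0$-subalgebra $R_0\subseteq k$. So $Y=\lim Y_R$, where $R$ runs over the finitely generated subalgebras containing $R_0$. Each $\X_R=[Y_R/\GL_n]$ is a quotient stack over $k_0$, and $k_0$ satisfies Hypothesis~\ref{hyp}.

In a given weight, all the algebras $A_{\X_R}$ and $A_\X$ are computed by the same stage $U_m$ of the Borel construction. Continuity for schemes therefore gives $A_\X\simeq\operatorname{colim}_RA_{\X_R}$. Both $\Spc$ and $\Spec^hH$ turn filtered colimits of algebras into limits of spaces. By Theorem~\ref{thm:small}, the comparison map of $A_\X$ is a limit of homeomorphisms.
\end{proof}

\section{The spectrum with rational coefficients}
In this section $\F=\Q$. Rational motivic cohomology is not known to be bounded, so Lemma~\ref{lem:cells} is not available. We replace the argument on degrees by one on parity.

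\subsection{Odd augmentation ideals}
Let $\mathcal D$ be a $\Q$-linear, rigidly-compactly generated, stably symmetric monoidal $\infty$-category. Following Kimura, call an object $N$ \emph{odd} if $\Sym^mN=0$ for some $m$, and \emph{even} if $N[-1]$ is odd. A tensor product of even objects is even \cite[Proposition~5.10]{Kim}. An extension of odd objects $N'$ and $N''$ is odd, because its symmetric powers are filtered with layers $\Sym^aN'\otimes\Sym^bN''$. A morphism from an odd object $N$ to the unit is $\otimes$-nilpotent, because its $m$-th power factors through $\Sym^mN$.

\begin{lemma}\label{lem:odd}
Let $A\to\unit$ be an augmented commutative algebra in $\mathcal D$. Suppose that the cofibre $\overline A$ of its unit is a direct sum of compact odd objects. Then base change along $A\to\unit$ detects $\otimes$-nilpotence of morphisms between compact $A$-modules.
\end{lemma}
\begin{proof}
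By duality, it suffices to consider $f\colon M\to A$ with $M$ compact. If the base change of $f$ vanishes, then $f$ factors through the fibre $J$ of $A\to\unit$. The bar resolution writes $J=\operatorname{colim}J_r$, with $J_0=0$ and
\[J_r/J_{r-1}\simeq A\otimes(\overline A[1])^{\otimes r}[-1].\]
Each of these layers is a direct sum of compact odd $A$-modules.

We show by induction on $r$ that any map from a compact module $M$ to $J_r$ factors through a compact odd module. The composite to $J_r/J_{r-1}$ factors through a finite subsum $N''$. The fibre $M'$ of $M\to N''$ is compact and maps to $J_{r-1}$, so it does so through a compact odd $N'$. The given map then factors through the pushout of $N'\leftarrow M'\to M$, which is an extension of $N''$ by $N'$.

By compactness $f$ factors through some $J_r$, and hence through an odd module. So it is $\otimes$-nilpotent.
\end{proof}

\subsection{Fields and schemes}
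If $S$ is the spectrum of a field or a connected smooth variety, the weight zero part of $A_S$ is $\Q$. So $A_S$ has a unique augmentation $\epsilon_S\colon A_S\to\Q$, and these augmentations are compatible with pullback.

\begin{prop}\label{prop:rational}
For every field $K$, base change along $\epsilon_K$ detects $\otimes$-nilpotence. The same holds for $A_Z\to A_{k(z)}\to\Q$, where $Z$ is a connected separated scheme of finite type over a perfect field and $z\in Z$.
\end{prop}
\begin{proof}
By continuity we may assume that $K$ has finite transcendence degree $d$ over its prime field. By transfers, base change to $\overline K$ is faithful, so we may also assume that $K$ is algebraically closed. We use induction on $d$.

If $d=0$, the computations of Quillen and Borel show that the cohomology of $K$ in positive weights is concentrated in degree $1$. Lemma~\ref{lem:odd} then applies to $A_K$ in the category of graded complexes.

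Let $d>0$, and choose an algebraically closed subfield $F$ of transcendence degree $d-1$. Then $\Spec(K)$ is a limit of smooth connected affine $F$-curves. A morphism killed by $\epsilon_K$ comes from a morphism $f$ over such a curve $C$, and $f$ is killed by $\epsilon_C$. Choose $o\in C(F)$. By induction, $o^*$ kills a power of $f$.

Let $h=M(C)^\vee$ be the direct image of the unit in $\DM(F;\Q)$. The category $\DTM_\gm(C;\Q)$ is the thick subcategory of $h$-modules generated by the twists of $h$, and $o^*$ is base change along an augmentation $h\to\unit$. By the Gysin sequence, the cofibre $\overline h$ is a finite extension of copies of $\unit(-1)[-1]$ and of the motive $h^1$ of the smooth completion of $C$. The former are odd, and so is the latter by \cite[Theorem~4.2]{Kim}. Lemma~\ref{lem:odd} shows that $f$ is nilpotent. This settles the case of fields.

Any two points of $Z$ are linked by a chain of connected smooth varieties mapping to $Z$. So they define homotopic augmentations of $A_Z$. A morphism killed by one of these augmentations is therefore nilpotent at every point of $Z$. By continuity and Noetherian induction, it is nilpotent on each stratum of a finite stratification. By (M1) it is nilpotent.
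\end{proof}

\begin{proof}[Proof of Corollary~E]
By Proposition~\ref{prop:rational} and (T2), the one-point spectrum of the algebra $\Q$ surjects onto $\Spc(A_k)$.
\end{proof}

\subsection{Quotient stacks}
Detection of $\otimes$-nilpotence by a map $A\to B$ is stable under base change along any $A\to A'$. Indeed, by compactness it extends to morphisms $A\to M$ with $M$ arbitrary. A morphism of $A'$-modules $A'\to M$ is then nilpotent as soon as its restriction $A\to M$ is.

\begin{proof}[Proof of Theorem~D]
As in \S\ref{sec:removing}, we may assume that $k$ is a prime field. Let $\q$ be a prime of $H(\Y)$, where now $\Y=[Y/T]$, and let $D$ be the attached subtorus. Choose a point in the component of $Z_2$ singled out by Lemma~\ref{lem:fixed}(2). Using its augmentation, put
\[B_\q=A_{BD\times Z_2}\otimes_{A_{Z_2}}\Q.\]
By (M3), $H(B_\q)=\Q[v_1,\dots,v_r]$, and this ring is a quotient of $H(\Y)$.

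By Lemma~\ref{lem:fixed}(1) and (T2), every point of $\Spc(A_\Y)$ over $\q$ lifts to $\Spc(A_{BD\times Z_2})$, necessarily to the chosen component. By Proposition~\ref{prop:rational} and base change, it lifts further to $\Spc(B_\q)$. By Lemma~\ref{lem:polynomial}, at most one point of $\Spc(B_\q)$ lies over $\q$. So the comparison map of $A_\Y$ is injective.

By (M2) and Lemma~\ref{lem:descent}(1), the comparison map of $A_\X$ is injective too. Lemma~\ref{lem:topology}, applied to the maps $A_\X\to B_\q$, completes the proof.
\end{proof}

\section{Remarks on the shape of the spectrum}
We finish with the product decomposition, and with two examples that limit its scope and that of Theorem~C.

\begin{proof}[Proof of Corollary~B]
Let $C(\X)$ be the polynomial ring $H^{2*,*}(\X)[\beta]$. Its homogeneous elements are of the form $x\beta^j$, so
\[\Spec^hC(\X)=\Spec^hH^{2*,*}(\X)\times\mathbb S.\]
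By Theorem~A, we must show that $\pi\colon\Spec^hH(\X)\to\Spec^hC(\X)$ is a homeomorphism. By continuity we may assume that $k$ is finitely generated. Then Hypothesis~\ref{hyp} holds, $\rho$ is nilpotent, and all test maps have $K$ algebraically closed. For these,
\[\Spec^hH(BD_K)=\Spec^h\F_p[\beta,v_1,\dots,v_r]=\Spec^h\F_p[v_1,\dots,v_r]\times\mathbb S.\]
These finitely many spaces cover the source of $\pi$, and by (M2) they are finite over its target. Hence $\pi$ is closed.

Every minimal prime of the subring $H^{2*,*}(\X)$ is contracted from $H(\X)$, and therefore lifts along a test map. The coordinate in $\mathbb S$ of such a lift can be chosen freely. So the closed image of $\pi$ contains all minimal primes, and $\pi$ is surjective.

Suppose that $\pi(\p_1)=\pi(\p_2)$. By (M2), $C([Y/T])$ is finite free over $C(\X)$ and
\[H([Y/T])=H(\X)\otimes_{C(\X)}C([Y/T]).\]
So $\p_1$ and $\p_2$ lift to primes $\q_1$ and $\q_2$ of $H(\Y)$ with the same contraction to $C([Y/T])$. They determine the same subgroup $D$. They also single out the same component of $Z$, because by \eqref{eq:concentration} the idempotents of these components lie in $H^{2*,*}([Y/T])[c^{-1}]$. Thus $\q_1$ and $\q_2$ lift along the same test map. The two lifts agree, since $C([Y/T])$ surjects onto $\F_p[\beta,v_1,\dots,v_r]$. Hence $\p_1=\p_2$.
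\end{proof}

\begin{example}\label{ex:real}
Take $p=2$ and $\X=B\Gm$ over $\R$. The Chow ring has two homogeneous primes and $H(\R)$ has four. However, in $H(\X)=\F_2[\rho,\tau,v]$ the classes $\rho^2$ and $\tau v$ have the same bidegree. The irreducible binary forms in these two classes cut out infinitely many distinct closed subsets. So $\Spc(\DTM_\gm(\X;\F_2))$ is infinite.
\end{example}

\begin{example}\label{ex:fail}
Let $k=\CC(t_1,t_2,\dots)$. As in Bass's study of perfect rings, form the telescope
\[M=\operatorname{colim}\bigl(\unit\xrightarrow{\{t_1\}}\unit(1)[1]\xrightarrow{\{t_2\}}\unit(2)[2]\longrightarrow\cdots\bigr)\]
in $\DTM(k;\F_p)$. Iterated residues show that all the symbols $\{t_1,\dots,t_m\}$ are non-zero, so $M\neq0$. On the other hand, $M$ vanishes over $\overline k$. The kernel of base change to $\overline k$ is thus a non-zero localising ideal. It contains neither of the two idempotents $\Gamma_\p\unit$, so the conclusion of Theorem~C fails for $\Spec(k)$.

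With rational coefficients, the same telescope on algebraically independent complex numbers is non-zero and is killed by $\epsilon_\CC$. So $\DTM(\CC;\Q)$ has a non-zero proper localising ideal, although its spectrum is a point.
\end{example}

\end{document}
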